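\documentclass{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\I}{\mathbb I}
\newcommand{\T}{\mathbb T}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
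\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Plectic points and Selmer groups over totally real quadratic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A plectic point is an element of a tensor product of $r$ groups of local points of an elliptic curve. Fornea and Gehrmann conjecture that it vanishes when the rank exceeds $r$, and that it is a determinant of global points when the rank is $r$.

We treat totally real quadratic extensions $K/F$ and ring class characters of arbitrary order, a setting with no Heegner points. Under ordinarity and large image hypotheses we prove the first assertion, and we prove the second one up to a $p$-adic scalar. For $r=1$ this shows that Darmon points over totally real fields come from global Selmer classes. The proof combines a $p$-adic Gross--Zagier formula for the whole plectic point with Eisenstein congruences on $\mathrm{GU}(2,2)$.
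\end{abstract}

\section{Introduction}

Fix a totally real field $F$, a modular elliptic curve $E/F$, a quadratic extension $K/F$, and a (narrow) ring class character $\xi$ of $K$ cutting out a field $H$. If $K$ is CM, a non-zero Heegner point forces the $\xi$-eigenspace $E(H)_\xi$ to have rank one. For other fields $K$ no systematic supply of algebraic points is known. Darmon \cite{Da} proposed a $p$-adic substitute when $K$ is a real quadratic field, and Greenberg \cite{Gr} extended it to totally real $F$.

Fornea and Gehrmann \cite{FG1} found a version of this construction aimed at higher rank. Let $S$ be a set of $r$ primes of $F$ above $p$, inert in $K$, at which $E$ has multiplicative reduction. Let $\kk$ be a large finite extension of $\Q_p$, and put $V=V_p(E)\otimes\kk$. Their \emph{plectic point} is an element
\[
P_\xi\in \hat E_S:=\bigotimes_{\p\in S}\hat E_\p,\qquad \hat E_\p:=E(K_\p)\hat\otimes\kk=H^1_f(K_\p,V).
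\]
The group $E(H)_\xi$ is contained in $\Sel_\xi:=H^1_f(K,V\otimes\xi^{-1})$. Since $\xi$ is trivial at $S$, there is a regulator map
\[
\det:\textstyle\bigwedge^r\Sel_\xi\longrightarrow\hat E_S,\qquad x_1\wedge\dots\wedge x_r\longmapsto\det(\loc_\p x_i)_{\p,i}.
\]
Suppose that $E(H)_\xi$ has rank at least $r$. The algebraicity conjecture of \cite[\S1.4]{FG1} says that $P_\xi$ is the determinant of $r$ global points. The Kolyvagin-type conjecture stated there says that $P_\xi\ne0$ forces the rank to be exactly $r$.

The known results concern special cases. For $F=\Q$ and quadratic $\xi$, Bertolini and Darmon \cite{BD} compared Darmon points with Heegner points. For $F=\Q$ and general $\xi$, the volume \cite{BDRSV} shows, under an auxiliary non-vanishing hypothesis, that one of the two Frobenius eigencomponents of $P_\xi$ comes from a Selmer class. For $r>1$ and $K$ a CM field, algebraicity of one eigencomponent is proved in polyquadratic situations in \cite{FG2}, and Fornea \cite{Fo} lifts plectic points to classes that are global in one tensor factor. Finally, two of the $2^r$ partial Frobenius eigencomponents of $P_\xi$ are known to be derivatives of $p$-adic $L$-functions. The minus part is an anticyclotomic derivative \cite{FG1}. The plus part is a derivative in the weight direction, by a theorem of Hern\'andez and Molina \cite{HM}, who proposed it as a first step towards algebraicity.

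In this paper we take $K$ totally real, as in Darmon's original setting, and we allow any $F$, any $r$ and characters $\xi$ of any order.

\begin{hypothesis}\label{hyp}
\begin{enumerate}
\item[(a)] The field $K$ is totally real and $r\geq1$. The conductor of $E$ is $\mathfrak f=\mathfrak n^+\mathfrak n^-\prod_{\p\in S}\p$. Here the primes of $\mathfrak n^+$ split in $K$, and $\mathfrak n^-$ is a product of an even number of distinct inert primes outside $S$. The conductor $\mathfrak c$ of $\xi$ is prime to $p\mathfrak f$.
\item[(b)] The prime $p\ge7$ is unramified in $K$. The curve $E$ has good ordinary reduction at the primes above $p$ outside $S$. The image of $G_F$ in $\mathrm{Aut}(E[p])$ contains $\SL_2(\mathbb F_p)$.
\end{enumerate}
\end{hypothesis}

The conditions on $\mathfrak f$ are those under which $P_\xi$ is defined in \cite{FG1}. Our main result, proved in \S\ref{final}, is the following.

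\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp} and $P_\xi\neq0$. Then $\dim\Sel_\xi\le r$ and $\dim\Sel_\xi\equiv r\pmod2$. If $\dim\Sel_\xi=r$, then $P_\xi=\det(w)$ for a generator $w$ of $\bigwedge^r\Sel_\xi$.
\end{theorem}

\begin{corollary}\label{cor}
Assume Hypothesis \ref{hyp}.
\begin{enumerate}
\item[(i)] Suppose that $E(H)_\xi$ has rank at least $r$ and that $P_\xi\ne0$. Then the rank is $r$, and the $\xi$-part of the $p$-primary Tate--Shafarevich group of $E/H$ is finite. Moreover
\[
P_\xi=c\cdot\det(P_1\wedge\dots\wedge P_r),\qquad c\in\kk^\times,
\]
where $P_1,\dots,P_r$ is a basis of $E(H)_\xi$.
\item[(ii)] If $r=1$, the Darmon point $P_\xi$ is the localization of a class in $\Sel_\xi$. If $P_\xi\neq0$, this class spans $\Sel_\xi$.
\end{enumerate}
\end{corollary}

The proof has two halves. In \S\ref{plectic} we let the Hida--Rankin $p$-adic $L$-function of \cite{HM} vary in anticyclotomic directions too. No anticyclotomic $\Z_p$-extension of $K$ is expected to exist, but such directions appear as limits of characters with auxiliary tame ramification. The leading term of the resulting function is the whole of $P_\xi$ (Proposition \ref{GZ}). The theorem follows once we know that the determinant of the Selmer complex divides the corresponding $L$-function.

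Such a divisibility usually comes from an Euler system. We use Eisenstein congruences instead, although they give the opposite divisibility, and only up to powers (\S\ref{eis}). We apply them at non-central points, where $L$-values do not vanish, and at auxiliary primes where the Euler factors do vanish. There the analytic and the algebraic leading terms are multilinear forms of the same degree, so a weak divisibility makes them proportional (\S\ref{comp}). Proportionality is a closed condition. It therefore extends to the central point and to weight two, where it gives the divisibility we want.

Several tools are borrowed. Klingen Eisenstein congruences on $\mathrm{GU}(2,2)$ are those of Skinner--Urban \cite{SU} and Wan \cite{Wan}, and we work over group rings as Dasgupta and Kakde do \cite{DK}. Bounding the denominator of an Eisenstein series by a period goes back to Harder (see \cite{Be}). Our tame leading terms are analogues of Kurihara's numbers \cite{Ku}, attached to primes of the kind used in \cite{MR}. Ultrafilter limits of such primes appear in \cite{Sw}.

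\subsection{On what is not proved}

The full algebraicity conjecture predicts that the scalar $c$ is algebraic. We do not prove this, and we construct no rational points. We also do not prove that $P_\xi\neq0$ in rank $r$. Finally, our Shimura variety is defined using $K$ as base field, so extensions $K/F$ of mixed signature are not covered.

\section{Setup and notation}

Hypothesis \ref{hyp} is in force throughout. We put $d=[F:\Q]$, and a bar denotes the conjugation of $K/F$. We fix an isomorphism $\mathbb C\simeq\bar\Q_p$. The field $\kk$, with ring of integers $\cO$, is enlarged whenever necessary. Reciprocity maps send uniformizers to arithmetic Frobenius elements, $\eps$ is the $p$-adic cyclotomic character, and $q_v$ is the norm of a prime $v$.

Choose an imaginary quadratic field in which $p$ splits and which ramifies at some prime not dividing the norm of $p\mathfrak{fc}\,\mathrm{disc}(K)$. Let $L$ be its composite with $K$, and let $\omega$ be the character of $L/K$. Let $\Sigma$ be a finite conjugation-stable set of primes of $K$ that contains the divisors of $2p\mathfrak{fc}\,\mathrm{disc}(L)$ and generates the class group. We also require that the ideal classes of the definite quaternion algebra $(L/K,-1)$ have representatives supported at the primes of $\Sigma$ not above $p$. The letter $Q$ always denotes a finite set of primes outside $\Sigma$. Let $K_\infty$ be the maximal pro-$p$ extension of $H(\mu_p)$.

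Let $\I$ be $\cO$ or a power series ring over $\cO$. We denote by $T$ a deformation of $E[p]|_{G_K}$ to $\I$, with determinant $\eps$ and unramified outside $p\mathfrak f$. We assume that at each $\p\mid p$ there is an exact sequence $0\to T^+\to T\to T^-\to0$ of $G_{K_\p}$-modules with $T^\pm$ free of rank one. Since $p\geq7$, the main theorem of \cite{Ma} shows that the image of $G_K$ contains a conjugate of $\SL_2(\Z_p)$. This group is perfect, so in a suitable basis of $T$:
\begin{equation}\label{big}
\text{the image of $G_{K_\infty}$ under $(T,\omega)$ contains }\SL_2(\Z_p)\times\{\pm1\}.
\end{equation}
The factor $\{\pm1\}$ comes from inertia at the extra prime ramified in $L$.

A prime $v\notin\Sigma$ is \emph{neutral} if $q_v\equiv1\pmod p$, $\xi(v)=1$, and $\Fr_v$ has no eigenvalue $\pm1$ on $E[p]$.

Let $\Sigma'\supseteq\Sigma$ be finite and let $v\notin\Sigma'$. Suppose that $q_v\equiv1\pmod{p^n}$ and that all $\Sigma'$-units are $p^n$-th powers modulo $v$. Class field theory then gives a character
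\begin{equation}\label{kappa}
\kappa_v:G_K\longrightarrow\Z/p^n
\end{equation}
which is totally ramified at $v$, unramified elsewhere, and split at $\Sigma'$. Its value at $\Fr_w$ is the $p^n$-th power residue symbol at $v$ of a generator of $w$ in the ring of $\Sigma'$-integers.

\subsection{Limits}

Fix a non-principal ultrafilter on $\mathbb N$. Every sequence in a compact space has a limit along it. In particular, a sequence of elements of $\I[(\Z/p^n)^e]$ has a limit in $\I[[t_1,\dots,t_e]]$, where $1+t_i$ is the $i$-th generator. Identities, units and divisibilities are preserved.

Perfect complexes of bounded rank, and maps and homotopies between them, are given by matrices, so they have limits too. Our Galois cochain complexes have bounded rank as soon as the \emph{number} of ramified primes is bounded. With finite coefficients, the cohomology of the limit is that of almost every term. Hence exact sequences, cup products and duality theorems pass to the limit. A class in a limit $H^1$ gives a cocycle on $\prod_nG_K$, which is a coboundary only if the class is zero. The same remarks apply to iterated limits.

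\section{Two norm-compatible systems}

Let $\cG_Q$ be the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $p$ and $Q$, and put $\Lambda_Q=\I[[\cG_Q]]$. For $v\notin\Sigma\cup Q$ let $a_v=\tr(\Fr_v|T)$ and
\[
P_v=1-a_vq_v^{-1}\xi(v)\Fr_v+q_v^{-1}\xi(v)^2\Fr_v^2\in\Lambda_Q .
\]
This is not a zero divisor, and it is a unit if $v$ is neutral. A family $X^Q\in\Lambda_Q$ is \emph{norm-compatible} if $X^{Q\cup v}$ maps to $P_vX^Q$ for all $Q$ and $v$.

\subsection{Selmer complexes}

Let $\tau$ be a character unramified outside $\Sigma\cup Q$, with values in a complete local $\I$-algebra. Put
\[
C^Q(\tau)=\mathrm{Cone}\Big(R\Gamma(G_{K,\Sigma\cup Q},T\otimes\tau)\longrightarrow\bigoplus_{\p\mid p}R\Gamma(K_\p,T^-\otimes\tau)\Big)[-1].
\]
This complex is perfect and commutes with base change \cite{Ne}. Its residual $H^0$ and $H^3$ vanish because $E[p]$ is absolutely irreducible. Its Euler characteristic is zero because $T$ is odd. It is therefore represented by a square matrix placed in degrees $1$ and $2$. Let $D^Q\in\Lambda_Q$ be the determinant of this matrix when $\tau$ is $\xi$ times the tautological character of $\cG_Q$.

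Adding a prime $v$ at which $\tau$ is unramified extends the complex by the two-term complex given by $1-\Fr_v$ on $T(-1)\otimes\tau$. Hence the $D^Q$ are norm-compatible up to units. Finitely many of them can be made exactly compatible by starting from a set that contains all the relevant $Q$. By compactness we may, and do, choose the whole family norm-compatible. Replacing $\xi$ by $\xi\omega$ gives a family $D_\omega^Q$.

\subsection{Modular symbols}\label{ms}

Let $\pi$ be a cuspidal representation of $\PGL_2/K$ of even weights $k_\sigma\geq2p$, unramified and ordinary at $p$. Assume that its Galois lattice is a module $T$ as above, with $\I=\cO$. We write $L^Q$ for $L$-functions without their factors at $\Sigma$, $Q$ and infinity. Let $\psi$ be the standard additive character, and put
\[
g_Q(\chi)=\prod_{v\in Q}\Big(-\sum_{a\in(\mathfrak o_K/v)^\times}\psi_v(a/\varpi_v)\chi_v(a)\Big).
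\]

\begin{proposition}\label{theta}
There is a norm-compatible family $\theta^Q\in\Lambda_Q$ such that, for $j\in\{0,p-1\}$ and $\chi$ of finite order,
\[
\theta^Q(\chi\eps^{-j})=c_j\,e_p(\xi\chi,j)\,g_Q(\chi)\,L^Q(\tfrac12+j,\pi\otimes\xi\chi).
\]
Here $c_j\ne0$ is independent of $Q$ and $\chi$, and $e_p$ is the usual interpolation factor at $p$.
\end{proposition}

\begin{proof}
This is the modular symbol construction of the ordinary $p$-adic $L$-function (see \cite{Di,BDJ}), applied to the following test vector. At $u\in\Sigma$ not above $p$, take the Kirillov function equal to $\xi_u^{-1}$ on the units and to zero elsewhere. At $v\in Q$ take
\begin{equation}\label{test}
\varphi_v(y)=-\psi_v(y/\varpi_v)\mathbf 1_{\mathfrak o_v^\times}(y),
\end{equation}
and give $1+\varpi_v\mathfrak o_v$ volume one. The vector $\varphi_v$ is an integral combination of translates of the spherical vector. Hence the denominator of the cohomology class is bounded independently of $Q$. The zeta integral of $\varphi_v$ is the factor of $g_Q$ at $v$. This factor is $1$ when $\chi_v$ is unramified, which gives the norm relation.
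\end{proof}

\subsection{Kolyvagin primes}

\begin{definition}
A \emph{Kolyvagin prime} $v$ is a sequence of degree one primes $v_n$ with the following properties.
\begin{itemize}
\item The elements $\Fr_{v_n}$ converge to some $\gamma_v\in G_{K_\infty}$ which acts on $T$ by a conjugate of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and satisfies $\omega(\gamma_v)=-1$.
\item There are characters $\kappa_{v_n}:G_K\to\Z/p^n$ as in \eqref{kappa}, and any given prime splits in $\kappa_{v_n}$ for large $n$.
\end{itemize}
We speak of a \emph{negative} Kolyvagin prime if $\gamma_v$ acts by minus such a matrix.
\end{definition}

Every $\gamma_v$ as in the first condition arises from such a sequence, since $K_\infty$ contains all $p$-power roots of elements of $K$. In a set $Q$ of Kolyvagin primes we take the $n$-th terms to be distinct. Given an ordinary set of primes $Q_0$ and a norm-compatible family $X$, the characters $\kappa_{v_n}$ produce a limit
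\[
X^{Q_0\cup Q}\in\Lambda_{Q_0}[[t_v:v\in Q]].
\]
We write $\partial_QX^{Q_0}\in\Lambda_{Q_0}$ for its coefficient of $\prod_{v\in Q}t_v$.

Now fix a point $\I\to\cO$, sets $Q_m$ of bounded cardinality, and characters $\chi_m:\cG_{Q_m}\to(\cO/p^m)^\times$. Let $M$ and $C$ be the limits of $T\otimes\xi\chi_m$ and $C^{Q_m}(\xi\chi_m)$, with $p$ inverted, and let $M^*$ be the Tate dual of $M$. We call $M$ \emph{regular} if
\[
H^0(K_\p,M^-)=H^2(K_\p,M^+)=0\quad(\p\mid p),\qquad H^2(K_u,M)=0\quad(u\in\Sigma\cup Q_m,\ u\nmid p).
\]

\begin{lemma}\label{koly}
Suppose that $M$ is regular, and let $h=\dim H^1(C)$.
\begin{enumerate}
\item[(i)] There are sets $Q(m)$ of $h$ Kolyvagin primes such that $\lim_m\partial_{Q(m)}D^{Q_m}(\chi_m)\ne0$. The analogous statement holds for $D_\omega$, with negative Kolyvagin primes.
\item[(ii)] Suppose also that $T$ and its filtrations are defined over $F$, that $Q_m$ is conjugation-stable, that $\chi_m$ is anticyclotomic, that $M\not\simeq M^*$, and that $h$ is even. Then $Q(m)$ can be taken conjugation-stable.
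\end{enumerate}
\end{lemma}

\begin{proof}
By regularity, $H^1(C)$ is a Selmer group $\Sel(M)\subseteq H^1(K,M)$, and $H^2(C)$ is dual to the dual Selmer group $\Sel(M^*)$. Both have dimension $h$. Choose bases $c_a$ and $c_a^*$.

Let $\Omega$ be the composite of $LK_\infty$ and the field cut out by $T$ over $\I$, and put $\mathcal N=\prod_mG_\Omega$. By \eqref{big}, $\Gal(\Omega/K)$ has a central element that acts as $-1$ on $M$ and $M^*$. So restriction to $\mathcal N$ is injective on $H^1$. Since $M$ is absolutely irreducible, the values of $(c_a)_a$ on $\mathcal N$ span $M^h$, and likewise for $M^*$. The joint values form an additive group, which is Zariski dense in its span.

Fix an element $\gamma$ as in the definition. By density we can find $\gamma_1,\dots,\gamma_h\in\mathcal N\gamma$ such that the matrices $(c_a(\gamma_i))$ and $(c_a^*(\gamma_i))$ are invertible, their entries being taken in the lines of $\gamma$-coinvariants. The components of the $\gamma_i$ define sets $Q=Q(m)$, and both Selmer groups localize injectively at $Q$.

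In case (ii) we may take $c_a^*=\bar c_a$. The joint values span $M^h\oplus M^{*h}$, because $M\not\simeq M^*$. So we can find $h/2$ elements $\gamma_i$ for which the square matrix $(c_a(\gamma_i),\bar c_a(\gamma_i))$ is invertible. The corresponding primes together with their conjugates have the same injectivity property.

Let $C'$ be the complex obtained from $C$ by adding $Q$. Poitou--Tate duality gives $H^2(C')\simeq\bigoplus_{v\in Q}H^2(K_v,M)$, which has dimension $h$. Therefore $H^1(C')=\Sel(M)$. The term of degree $h$ of the determinant in the variables $t_v$ is the determinant of the Bockstein map $H^1(C')\to H^2(C')$. At $v$ this map is the cup product with $\sum_wt_w\kappa_w$. On unramified classes it sends $c$ to $t_v\,c(\gamma_v)$, up to a non-zero scalar. Its determinant is thus a non-zero multiple of $\prod t_v$.
\end{proof}

\section{Eisenstein congruences}\label{eis}

Fix $\pi$ as in \S\ref{ms}, a set $Q_0$, and a finite order character $\chi$ of $\cG_{Q_0}$. Put
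\[
\Sigma'=\Sigma\cup Q_0,\qquad\nu=\xi\chi,\qquad j=p-1,\qquad s=j-\tfrac12,\qquad\tau=\nu\eps^{-j}.
\]
Assume that $\nu^2$ is ramified at every prime above $p$. Let $Q$ be a set of primes outside $\Sigma'$ that are inert in $L$ and have $q_v\equiv1\pmod p$. Let $\bk:G_K\to\Gamma$ be a finite abelian $p$-quotient, unramified outside $Q$ and split at $\Sigma'$. In this section $L'$ denotes $L^{Q_0\cup Q}$, and \emph{bounded} means bounded in terms of $\pi$, $\nu$, $\Sigma'$ and $\#Q$ only. The letters $a$ and $c$, used as exponents, denote bounded integers.

We need six elements of $\cO[\Gamma]$.
\begin{itemize}
\item We let $\theta$, $D$, $D_\omega$ be the values of $\theta^{Q_0\cup Q}$, $D^{Q_0\cup Q}$, $D_\omega^{Q_0\cup Q}$ at $\chi\eps^{-j}\bk$. The values of $\theta$ at the characters $\kappa$ of $\Gamma$ are $g_Q(\kappa)L'(s+1,\pi\otimes\nu\kappa)$, up to a non-zero constant independent of $Q$ and $\kappa$.

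\item In the same sense, $\theta_\omega$ interpolates $g_Q(\kappa)L'(s,\pi\otimes\nu\omega\kappa)$. It is constructed as in Proposition \ref{theta}.

\item In the same sense, $\zeta$ interpolates $g_Q(\kappa^2)L'(2j,\nu^2\kappa^2)$. To see that it is integral, let $e_v$ be the idempotent of inertia at $v$, and let $\mathrm{St}^{Q}$ be the Stickelberger element interpolating $L^{Q_0\cup Q}(1-2j,\nu^{-2}\kappa^{-2})$. By the functional equation, $\zeta$ is a fixed constant times a unit times
\[
\sum_{Q_1\subseteq Q}\mathrm{St}^{Q\setminus Q_1}\prod_{v\in Q_1}(q_v^{-1}-1)e_v .
\]
Each $(q_v-1)e_v$ is integral, and the Stickelberger elements have bounded denominators by \cite{DR}.

\item Define $C_+$ and $C_-$ in the same way as $C^{Q_0\cup Q}$, but for the modules $(\tau\bk)^2\eps$ and $(\tau\bk)^2\eps\omega$, with the whole module in place of $T^-$. They are represented by matrices in degrees $1$ and $2$. The matrix of $C_+$ is square, because $\tau^2\eps$ is odd. We let $\Delta=\Delta_+\Delta_-$, where $\Delta_+$ is its determinant and $\Delta_-$ is any maximal minor for $C_-$.
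\end{itemize}

\begin{proposition}\label{div}
In $\cO[\Gamma]$, the element $\theta\zeta$ divides $\theta_\omega\Delta\,(pDD_\omega)^a$ for a bounded $a$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The Eisenstein series}

Let $\mathbf U=\mathrm{GU}(2,2)$ be the quasi-split unitary similitude group of $L/K$. Its Siegel parabolic is $\mathbf{MN}$, where $\mathbf N$ is the group of hermitian $2\times2$ matrices. Let $\mathbf P$ be the stabilizer of an isotropic line. Modulo the centre, its Levi factor consists of pairs $(z,h)\in L^\times\times\GL_2$, where $z$ acts on the line. Put
\[
\mathbf H=\Big\{\mathrm{diag}(h,h):h=\begin{pmatrix}x&y\\-y^c&x^c\end{pmatrix}\Big\}\Big/K^\times,\qquad\omega(h):=\omega(\det h).
\]
The group $\mathbf{HN}$ has two orbits on rational isotropic lines: the lines inside the Siegel Lagrangian, and an open orbit $\mathbf P\backslash\mathbf Pw\mathbf{HN}$. The stabilizer for the open orbit is $\mathbf S=(L^\times/K^\times)\mathbf N_0$, where $\mathbf N_0$ maps isomorphically to the unipotent subgroup of $\GL_2$.

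For a character $\kappa$ of $\Gamma$, consider the normalized induction from $\mathbf P$ of
\[
(z,h)\longmapsto(\nu\kappa|\cdot|^s)(zz^c/\det h)\,\pi(h).
\]
We realize $\pi$ in its Whittaker model, and we choose a section $\bigotimes f_u$ as follows.
\begin{itemize}
\item Outside $\Sigma'\cup Q$ it is the normalized spherical section.
\item At infinity it is the holomorphic vector-valued section of weight $(k_\sigma/2,j+1)\boxtimes(k_\sigma/2,j+1)$.
\item At $v\in Q$, let $U_v$ be the principal congruence subgroup of level $v$. Then $f_v$ is $U_v$-invariant and supported on $\mathbf P(K_v)wU_v$, and its value at $w$ is the spherical Whittaker function.
\item At $\p\mid p$ the induced representation is the irreducible principal series $\mu\times\nu|\cdot|^s\times\nu^{-1}|\cdot|^{-s}\times\mu^{-1}$ of $\GL_4(K_\p)$, where $\pi_\p=\mu\times\mu^{-1}$. Its slopes match the infinitesimal character $(\pm\frac{k_\sigma-1}2,\pm s)$, so it is ordinary. We take for $f_\p$ the ordinary vector.
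\item At the other primes of $\Sigma'$ the section is chosen in Lemma \ref{period}.
\end{itemize}
The data at $\Sigma'$ and at infinity do not depend on $Q$ or $\kappa$. Since $s>3/2$, the Eisenstein series $\mathcal E_\kappa$ converges absolutely and is holomorphic. These series are the specializations of one form $\mathcal E$ with coefficients in $\bar\Q_p[\Gamma]$. It is an ordinary eigenform with eigenvalues in $\cO[\Gamma]$. Its Galois representation is the restriction to $G_L$ of
\begin{equation}\label{rho}
\rho_1\oplus\rho_2\oplus\rho_3=T\oplus(\tau\bk)^{-1}\oplus\tau\bk\eps .
\end{equation}
By decreasing Hodge--Tate weights, the characters at $p$ are $T^+,\rho_2,\rho_3,T^-$.

\subsection{A Shalika period}

Let $\langle\cdot\rangle$ be the $\mathbf H(K\otimes\mathbb R)$-invariant functional on the space of values of $\mathcal E$. For $m_p\in\mathbf M(K\otimes\Q_p)$ put
\[
\mathcal B(\mathcal E_\kappa)=\int_{[\mathbf H]}\int_{[\mathbf N]}\langle\mathcal E_\kappa(nhm_p)\rangle\,\psi(-\tr n)\,\omega(h)\,dn\,dh .
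\]
We normalize $dh$ so that, for $v\in Q$, the principal congruence subgroup of level $v$ has volume one. This is a Bessel period of the kind studied in \cite{GPR}. We compute it directly.

\begin{lemma}\label{period}
One can choose $m_p$ and the sections at $\Sigma'$, independently of $Q$ and $\kappa$, so that
\[
\mathcal B(\mathcal E_\kappa)=C\cdot\prod_{v\in Q}\frac{q_v+1}{q_v^3}\cdot\frac{L'(s,\pi\otimes\nu\omega\kappa)}{L'(s+1,\pi\otimes\nu\kappa)\,L'(2s+1,\nu^2\kappa^2)},
\]
where $C\ne0$ is independent of $Q$ and $\kappa$.
\end{lemma}

\begin{proof}
The closed orbit contributes only to singular Fourier coefficients. The open orbit unfolds to a fixed volume times the product of the local integrals
\[
Z_u=\int_{\mathbf S(K_u)\backslash\mathbf{HN}(K_u)}f_u(wnh)(1)\,\psi(-\tr n)\,\omega(h)\,dn\,dh,
\]
where $f_\p$ is translated by $m_p$. For $v\in Q$ the integrand is the characteristic function of a single residue class, and $Z_v=q_v^{-3}(q_v+1)$. For $u\in\Sigma'$, the functional $Z_u$ is non-zero on suitable sections supported in the open orbit. When $u\nmid p$ we fix such a section, with algebraic values.

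\emph{Primes above $p$.} Here $Z_\p$ is a non-zero Shalika functional. Write the representation of $\GL_4(K_\p)$ as $\sigma\times\sigma^\vee$, induced from $\mathbf{MN}$, where $\sigma=\mu^{\pm1}\times(\nu|\cdot|^s)^{\pm1}$. Choose the signs so that the ordinary vector is supported on the big cell. There it equals $\mathbf 1_{\mathbf N(\mathfrak o_\p)}\otimes e\otimes e'$, with non-zero $e\in\sigma$ and $e'\in\sigma^\vee$.

The two smaller cells carry no Shalika functional. On all their orbits but one, $\psi\circ\tr$ is non-trivial on a subgroup that acts trivially on the fibre. On the remaining orbit, the diagonal torus of $\mathbf H$ acts on the fibre through an unramified twist of the central character of $\sigma$ or its inverse, and this character is ramified.

So on sections supported in the big cell, $Z_\p$ is a non-zero multiple of the integral against $\psi(-\tr n)$ followed by the pairing $\sigma\otimes\sigma^\vee\to\mathbb C$. Since $\sigma$ is irreducible, this is non-zero on some $\mathbf M(K_\p)$-translate of $f_\p$. This fixes $m_p$.

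\emph{Infinite places.} Put $m=k_\sigma/2-j-1\geq0$. Up to a non-zero constant, $Z_\sigma$ is
\[
\int_{\mathbb R+i}\int_{\mathbb C}z^{-2j-2}\big(1+|u|^2z^{-2}\big)^me^{-2\pi i(z+|u|^2/z)}\,du\,dz .
\]
Expanding the binomial, we find a non-zero multiple of
\[
\sum_{b=0}^m\binom mb\frac{(-1)^b\,b!}{(2j+b)!}=\frac1{(2j-1)!\,(2j+m)}\neq0 .
\]

\emph{Unramified primes.} Write $q$, $\varpi$ and $\omega=\omega(\varpi)$ for the local data. Put $X=\nu\kappa(\varpi)q^{-s}$ and $L_u(s,\pi\otimes\nu\kappa)=\sum\lambda_nX^n$. We use the isogeny with $\mathrm{SO}(6)$. The quadratic space is $\langle e_1,f_1\rangle\oplus\mathbf N$, with form $\mathsf q$, and $\mathbf P$ stabilizes an isotropic plane $\langle f_1,f_2\rangle$ with $f_2\in\mathbf N$. The trace is $y\mapsto(y,\beta)$, where $\mathsf q(\beta)$ is a unit and $(f_2,\beta)=1$. The group $\mathbf H$ is $\mathrm{SO}(\beta^\perp)$.

Let $W$ be the spherical Whittaker function. By Godement--Jacquet, $L_u(s+1,\pi\otimes\nu\kappa)f_u(g)$ is the integral of $W(x^{-1})\,\nu\kappa(\det x)|\det x|^{s+3/2}$ over those $x\in\GL_2(K_u)$ for which the frame $x\binom{f_1}{f_2}g$ is integral. The Iwasawa decomposition of $x$ gives
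\[
L_u(s+1,\pi\otimes\nu\kappa)Z_u=\sum_{n\ge b\ge0}q^{-n-2b}\lambda_{n-b}X^{n+b}\int\omega(h)\,\mathcal S_b(\varpi^nf_2h)\,dh .
\]
Here $h$ runs over the classes modulo $L_u^\times$ for which $y=\varpi^nf_2h$ is integral, and
\[
\mathcal S_b(y)=\sum_{\substack{z\bmod\varpi^b\\ \mathsf q(z)\equiv(y,z)\equiv0}}\psi\big(-(z,\beta)/\varpi^b\big).
\]
Detect the two congruences by additive characters, with variables $t$ and $t'$. For $b\geq1$ we have $\mathsf q(t'y-\beta)\equiv\mathsf q(\beta)\pmod{\varpi^b}$, and this is a unit. So only units $t$ contribute, and the Gauss sum over $z$ equals $\omega^bq^{2b}\psi(-\mathsf q(\beta)/t\varpi^b)$. Hence $\mathcal S_0=1$, $\mathcal S_1=-\omega q$, and $\mathcal S_b=0$ for $b\geq2$.

The classes $h$ correspond to the vertices of the tree, modulo $L_u^\times$, at distance at most $n$ from the vertex or apartment of $L_u^\times$. Thus
\[
\int\omega(h)\,dh=1+\sum_{i=1}^n\omega^i(q-\omega)q^{i-1}=(\omega q)^n .
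\]
The whole sum is therefore $L_u(s,\pi\otimes\nu\omega\kappa)(1-q^{-1}X^2)$, as required.
\end{proof}

\subsection{The congruence ideal}

We recall Hida theory for the subgroup of $\mathbf U$ with rational similitudes. See \cite[Theorem 7.1]{Hi} and \cite[\S7]{EHLS}, and see \cite{SU,Wan} for the Galois representations. Fix a tame level that is hyperspecial outside $\Sigma'\cup Q$. Let $\mathcal V$ be the module of ordinary cuspidal $p$-adic modular forms with coefficients in $\kk/\cO$. Let $\T$ be the algebra generated on $\mathcal V$ by the weight algebra, the $U_p$-operators and the Hecke operators at good split primes.
\begin{itemize}
\item The dual of $\mathcal V$ is finite projective over the weight algebra, and it is classical in all sufficiently regular weights. Hence $\T$ is finite and reduced, and on each irreducible component the classical points are dense and have Zariski dense weights.
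\item The algebra $\T$ carries a four-dimensional pseudocharacter of $G_{L,\Sigma'\cup Q}$ and, at each prime above $p$, local characters $\chi_1,\dots,\chi_4$. At a classical point the associated representation $\rho$ is de Rham and satisfies $\rho^c\simeq\rho^\vee\otimes\eps$. Locally at $p$ it is upper triangular, with diagonal $\chi_1,\dots,\chi_4$ and strictly decreasing Hodge--Tate weights.
\end{itemize}
Let $\mathfrak a\subseteq\cO[\Gamma]$ be the ideal generated by the eigenvalues on $\mathcal E$ of the Hecke operators that vanish in $\T$. We obtain a homomorphism $\T\to A:=\cO[\Gamma]/\mathfrak a$.

\begin{lemma}\label{int}
We have $p^c\mathfrak a\,\mathcal B(\mathcal E)\subseteq\bar\Z_p[\Gamma]$.
\end{lemma}

\begin{proof}
Consider the Fourier expansions at the cusps of the Igusa tower, that is, at finite adelic points $g$ with $g_p\in\mathbf M(\mathfrak o_K\otimes\Z_p)$. The singular coefficients of $\mathcal E$ are given by the section itself. Each of them is the product of an element of $\Gamma$, a $p$-adic unit, and a Fourier coefficient of a prime-to-$p$ translate of one of finitely many forms in $\pi$. These forms do not depend on $Q$. So $p^c\mathcal E$ has integral singular coefficients.

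By the $q$-expansion principle, the highest weight component of $p^c\mathcal E$, taken modulo integral forms, lies in $\mathcal V\otimes\bar\Z_p[\Gamma]$. It is therefore killed by $\mathfrak a$. The level at $p$ is fixed, and the translates of the highest weight functional under a fixed open subgroup of $\mathbf M(\mathfrak o_K\otimes\Z_p)$ span all functionals. So, after increasing $c$, all Fourier coefficients of $p^c\mathfrak a\,\mathcal E$ are integral.

By the choice of $\Sigma$, the relevant double cosets of $\mathbf H$ have representatives $h$ that are supported on $\Sigma'\cup Q$ and integral at $p$. Taking the tame level small enough, we can apply the argument to each translate of $\mathcal E$ by the prime-to-$p$ part of such an $h$. By weak approximation, $m_p$ can be moved into the index of the Fourier coefficient using a fixed finite set of rational matrices. With our measure, $\mathcal B(\mathcal E)$ is then a fixed constant times a combination of these coefficients with bounded denominators.
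\end{proof}

\begin{lemma}\label{lattice}
We have $\Delta\,(pDD_\omega)^a\in\mathfrak a$.
\end{lemma}

\begin{proof}
Assume that $A\ne0$, and localize $\T$ accordingly. The three constituents in \eqref{rho} are residually absolutely irreducible on $G_L$. They are residually distinct, since $\xi^2\eps$ modulo $p$ is odd and differs from $\omega$. By \cite[\S\S1.4--1.5]{BC}, the quotient of $\T[G_L]$ by the kernel of the pseudocharacter is a generalized matrix algebra, with finite $\T$-modules $\cA_{il}$ for $1\le i,l\le3$. For $i\ne l$, the products $\cA_{il}\cA_{li}$ vanish in $A$.

For $\{i,l,n\}=\{1,2,3\}$ put $X_{il}=(\cA_{il}/\cA_{in}\cA_{nl})\otimes_\T A$. The $l$-th column has a quotient which is an extension of $\rho_l$ by $\rho_i\otimes X_{il}$. Let $I$ be the Pontryagin dual of $\cO[\Gamma]$. Pushing out the extension gives an injection
\[
\Hom(X_{il},I)\hookrightarrow H^1\big(G_{L,\Sigma'\cup Q},\Hom(\rho_l,\rho_i)\otimes I\big).
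\]
The residual cohomology groups have bounded dimension. So all $X_{il}$, and hence all $\cA_{il}$, have a bounded number of generators.

At each prime above $p$, fix an inertia element $g_0$ on which $T^+,\rho_2,\rho_3,T^-$ take distinct values $a_1,\dots,a_4\in\cO$. These values do not depend on $Q$, because $\bk$ is trivial at $p$. For $g$ in the decomposition group we have
\[
(g_0-\chi_1(g_0))\,(g-\chi_2(g))\,(g_0-\chi_3(g_0))\,(g_0-\chi_4(g_0))=0 ,
\]
since this holds at every classical point. Apply this identity to the generator of the second column. It shows that the local extensions of $\rho_2$ by $T^-\otimes X_{12}$ and by $\rho_3\otimes X_{32}$ are killed by $\prod_{i<l}(a_i-a_l)$.

Consequently $p^c\Hom(X_{12},I)$ lies in the image of the $H^1$, with coefficients in $I$, of the two Selmer complexes whose determinants are $D$ and $D_\omega$. Therefore $p^cDD_\omega$ kills $X_{12}$. In the same way, the dual of $H^1((C_+\oplus C_-)\otimes I)$ maps to $X_{32}$ with cokernel killed by $p^c$; here we use that $a_3-a_2$ kills the local $H^0$. The Fitting ideal of this dual contains $\Delta$, so $p^c\Delta\in\Fitt(X_{32})$.

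The kernel of $\cA_{32}\otimes A\to X_{32}$ is a quotient of $\cA_{31}\otimes X_{12}$. It follows that the ideal
\[
\mathfrak b=\Fitt_\T(\cA_{32})\cdot\Fitt_\T(\cA_{12}/\cA_{13}\cA_{32})
\]
satisfies $\Delta(pDD_\omega)^a\in\mathfrak bA$. Note that $\mathfrak b$ kills $\cA_{12}$ and $\cA_{32}$.

Let $\alpha(g)\in\T$ be the $(2,2)$-entry of $g$. Put $h_0=\prod(\alpha(g_0)-\chi_i(g_0))$, where the product is over the primes above $p$ and over $i\ne2$. Its image in $A$ is that of a fixed non-zero element of $\cO$. So it remains to show that $h_0\mathfrak b=0$.

Suppose not. Then $h_0\mathfrak b$ is non-zero at a set of classical points with Zariski dense weights. At such a point $\alpha$ is a subcharacter of $\rho$, and it equals $\chi_2$ at every prime above $p$. It thus comes from an algebraic Hecke character of $L$. Write $h_{\sigma,1}>\dots>h_{\sigma,4}$ for the Hodge--Tate weights of $\rho$. By purity of Hecke characters,
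\[
h_{\sigma,2}+h_{\sigma c,2}=1+h_{\sigma,2}-h_{\sigma,3}
\]
is independent of $\sigma$. Since $K\ne\Q$, this is a non-trivial linear condition on the weight, a contradiction.
\end{proof}

The numbers $g_Q(\kappa)$ are the values of a unit of $\bar\Z_p[\Gamma]$, because $\Gamma$ is a $p$-group and $g_Q(1)=1$. So Lemma \ref{period} says that $\theta\zeta\,\mathcal B(\mathcal E)$ equals $\theta_\omega$ times a unit and a fixed non-zero constant. Proposition \ref{div} now follows from Lemmas \ref{int} and \ref{lattice}, by faithful flatness of $\bar\Z_p$ over $\cO$.

\section{Proportionality of tame leading terms}\label{comp}

\begin{theorem}\label{prop}
Let $\pi$ be as in \S\ref{ms}, let $Q_0$ be a set of primes, and let $Q$ be a finite set of Kolyvagin primes. Then $\theta^{Q_0\cup Q}\equiv\partial_Q\theta^{Q_0}\prod t_v$ modulo terms of degree greater than $\#Q$, and
\[
\theta^{Q_0}\cdot\partial_QD^{Q_0}=D^{Q_0}\cdot\partial_Q\theta^{Q_0}\qquad\text{in }\Lambda_{Q_0}.
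\]
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to good points.} The theorem asserts that certain elements of $\Lambda_{Q_0}$ vanish. In Steps 2--4 we show that they vanish at $\chi\eps^{-j}$, in the notation of \S\ref{eis}, under three conditions:
\begin{enumerate}
\item[(a)] $\chi$ is ramified at some prime of $Q_0$;
\item[(b)] $\nu^2$ is ramified at every prime above $p$;
\item[(c)] $H^1(C_\pm)\otimes\kk=0$ when there are no auxiliary primes and $\Gamma=1$.
\end{enumerate}
Let us see that this is enough. Conditions (b) and (c) hold for all but finitely many cyclotomic twists of a given $\chi$. For (c), note that the local cohomology away from $p$ is torsion, so the classes in question are locally trivial everywhere; now use that the unramified Iwasawa module is torsion. Hence our elements vanish at every finite order $\chi$ satisfying (a).

Next add to $Q_0$ a neutral prime $w$ that carries a character \eqref{kappa} of order $p^n$. The corresponding elements of $\Lambda_{Q_0}[\Z/p^n]$ vanish at all non-trivial characters of $\Z/p^n$. So their augmentations are divisible by $p^n$. These augmentations are unit multiples of the original elements, and $n$ is arbitrary.

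\emph{Step 2: coordinates.} The representations $T\otimes\tau$ and $T\otimes\tau\omega$ are regular, by purity and (b). By Lemma \ref{koly} there is a set $Q'$ of negative Kolyvagin primes such that $\partial_{Q'}D_\omega^{Q_0}(\chi\eps^{-j})\ne0$.

For each $v\in Q\cup Q'$ and each large $n$, choose a neutral prime $w=w_{v,n}$, inert in $L$, with $\chi(w)\ne1$. We require that $\kappa_w:G_K\to\Z/p^n$ exists, is split at $\Sigma'$, takes the value $1$ at $\Fr_{v_n}$, and vanishes at $\Fr_{v'_n}$ for the other $v'\in Q\cup Q'$.

These are compatible Chebotarev conditions. Those on $\kappa_w$ concern a Kummer extension of $K(\mu_{p^n})$. It is linearly disjoint from the abelian extensions of $K$, because $\mu_p\not\subset K$. The condition on $\chi$ is independent of the others by (a), and the condition on $E[p]$ is independent by \eqref{big}.

We apply Proposition \ref{div} to all the primes $v_n$ and $w_{v,n}$, with $\bk$ the product of their characters, and pass to the limit. This gives
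\begin{equation}\label{limdiv}
\theta\zeta\mid\theta_\omega\Delta_+\Delta_-(DD_\omega)^a\qquad\text{in }\kk[[t_v,y_v:v\in Q\cup Q']].
\end{equation}
Here $1+y_v$ is the value of $\bk$ on a Frobenius element at $v$ killed by $\kappa_v$. By the choice of the primes $w$, the $t_v$ and $y_v$ form a system of coordinates.

\emph{Step 3: initial forms.} Give $t_v$ degree $2$ and $y_v$ degree $1$. For $v\in Q$, the Euler factor $P_v$ tends to $y_v^2$ modulo $t_v$. By norm-compatibility, $\theta$ and $D$ lie in
\[
\bigcap_{v\in Q}(t_v,y_v^2)=\prod_{v\in Q}(t_v,y_v^2).
\]
For $X\in\{\theta,D\}$, let $F_X$ be the part of $X$ of degree $2\#Q$. It is linear in each pair $(t_v,y_v^2)$ with $v\in Q$, and it involves no other variable. Let $u\neq0$ be the value at the origin of the product of the Euler factors at $Q'$ and at the primes $w$.

Setting $t_v=0$ for $v\in Q$, we see that the coefficient of $\prod y_v^2$ in $F_X$ is $u\,X^{Q_0}(\chi\eps^{-j})$. Now kill instead the ramification at $Q'$ and at the primes $w$. Then each $y_v$ becomes a series without constant term in the variables $t_{v'}$, $v'\in Q$. This proves the congruence in the theorem. It also shows that the coefficient of $\prod t_v$ in $F_X$ is $u\,\partial_QX^{Q_0}(\chi\eps^{-j})$. So we must prove that $F_D$ is a multiple of $F_\theta$. Note that $F_\theta\ne0$, because the Euler product $L(s+1,\pi\otimes\nu)$ converges absolutely.

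The same reasoning applies to $\theta_\omega$ and $D_\omega$ at $Q'$. Their parts of degree $2\#Q'$ are non-zero, by absolute convergence and by the choice of $Q'$ respectively. So their initial forms involve only the variables attached to $Q'$.

For $\zeta$ and $\Delta_+$, the Euler factor at $v\in Q\cup Q'$ tends to $1-(1+y_v)^2$ modulo $t_v$. At the primes $w$ it is invertible, since $\nu(w)^2\ne1$. Hence both series lie in $\prod_{v\in Q\cup Q'}(t_v,y_v)$. Their initial forms are non-zero multiples of $\prod y_v$, by absolute convergence and by (c) respectively. Finally, all auxiliary primes are inert in $L$, so their local complexes for $C_-$ are acyclic. By (c) we can choose $\Delta_-$ with non-zero constant term.

\emph{Step 4: conclusion.} Suppose that $F_D\ne0$. Take initial forms in \eqref{limdiv} and cancel $\prod y_v$. We find that $F_\theta$ divides a power of $F_D$. As a polynomial in the $t_v$ and $y_v^2$, the form $F_\theta$ is multilinear, hence squarefree. So it divides $F_D$. The two forms have the same degree, so they are proportional.

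By Lemma \ref{koly}, we have $F_D\ne0$ for at least one set $Q$. Proportionality for that set gives $D^{Q_0}(\chi\eps^{-j})\ne0$. This in turn gives $F_D\ne0$ for every $Q$.
\end{proof}

\section{Hida families and plectic points}\label{plectic}

\subsection{Plectic points}

Let $B/F$ be the totally indefinite quaternion algebra of discriminant $\mathfrak n^-$, and put $G=B^\times/F^\times$. Fix an embedding $\iota:K\hookrightarrow B$ that is optimal of conductor $\mathfrak c$ for an Eichler order of level $\mathfrak n^+$. For a $\kk[G(F_p)]$-module $N$ we use the groups $H^i(G(F)_+,\mathcal A^{p\cup\infty}(N))$ of \cite[\S4]{HM}, at any fixed tame level. We write $H^i(N)$ for their part of sign $\xi_\infty$, localized at the Hecke eigensystem of $E$.

At $\p\in S$, the representation attached to $E$ is the Steinberg representation $\mathrm{St}_\p$ twisted by an unramified character of order at most two. We leave this twist implicit. For $I\subseteq S$ let $W_I$ be the space of bounded functionals on the tensor product of three kinds of factors: the trivial representations at $I$, the Steinberg representations at $S\setminus I$, and the principal series of $E$ at the other primes above $p$. The curve $E$ gives a class $\phi\in H^d(W_\emptyset)$. We have
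\begin{equation}\label{van}
H^i(W_I)=0\qquad\text{for }i<d+\#I .
\end{equation}
Indeed, resolve each factor on its Bruhat--Tits tree, as in \cite{FG1} and \cite[\S4]{HM}. The eigensystem occurs in the cohomology of arithmetic groups only in degree $d$. It does not occur at maximal level at $\p\in S$, so each prime of $I$ shifts the degree by one.

For $\p\in S$, Tate's uniformization identifies $\hat E_\p$ with $(K_\p^\times/q_{E,\p}^\Z)\hat\otimes\kk$. Write $[z]$ for the class of $z\in K_\p^\times$. Let $\mathfrak E_\p$ be the space of pairs $(\varphi,y)$, where $y\in\kk$ and $\varphi:F_\p^2\setminus0\to\hat E_\p$ is continuous with $\varphi(tv)=\varphi(v)+y[t]$, modulo constant functions $\varphi$. It is an extension of $\kk$ by the continuous Steinberg representation with values in $\hat E_\p$.

By \cite{FG1,GR}, the class $\phi\otimes\mathrm{id}$ extends to a class $\tilde\phi$ with coefficients in the $\hat E_S$-valued functionals on $\bigotimes_{\p\in S}\mathfrak E_\p$. The extension is unique by \eqref{van}. Let $\tau_\p\in K_\p$ satisfy $\iota(z)\binom{\tau_\p}1=\bar z\binom{\tau_\p}1$. (The other fixed point would exchange $\xi$ and $\xi^{-1}$ in our results.) The point $P_\xi$ is obtained in two steps. First one evaluates $\tilde\phi$ on
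\begin{equation}\label{vec}
\bigotimes_{\p\in S}\big((c,d)\mapsto[c\tau_\p+d],\ 1\big)
\end{equation}
and on the spherical vectors at the other primes above $p$. Then one takes the cap product with $\xi\cap\eta$, where $\eta$ is the fundamental class of the torus. See \cite[\S7.1]{HM}. Non-zero scalar factors in this definition will play no role.

\subsection{The Hida--Rankin $p$-adic $L$-function}

Let $\I=\cO[[x_\sigma]]$, indexed by the embeddings $\sigma:F\to\kk$, be the ring of a small polydisc in weight space centred at weight two. We recall from \cite[\S6]{HM}, which relies on \cite{BDJ}, the Hida family through $E$; see also \cite{GR}.

For $\q\mid p$ there are characters $\hat\chi_\q:F_\q^\times\to\I^\times$, given on the units by the weight. There is a Hecke eigenclass $\Phi$, with coefficients in the dual of the continuous induction of $\prod\hat\chi_\q$, which specializes at the origin to a non-zero multiple of $\phi$. From now on $T$ is the self-dual Galois representation of the family. At $\q$, the quotient $T^-$ is given by $\hat\chi_\q^{-1}$. For $\p\in S$ we have, after inverting $p$,
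\begin{equation}\label{GS}
\hat\chi_\p^2\equiv1\pmod{(x_\sigma:\sigma\mid\p)},\qquad\hat\chi_\p^2(q_{E,\p})\equiv1\pmod{(x)^2}.
\end{equation}
The first congruence says that the family remains Steinberg at $\p$ while its weight at $\p$ is two. The second is the formula of Greenberg--Stevens type for the $\mathcal L$-invariant \cite[\S6.5]{HM}.

Call a point \emph{classical} if it corresponds to a form of level prime to $p$ with even weights at least $2p$. Such points are Zariski dense in every neighbourhood of the origin. The base change to $K$ of the form at a classical point $x$ is as in \S\ref{ms}, so it has elements $\theta_x^Q$.

Let $Q$ be a conjugation-stable set of primes that are split over $F$. Let $\cG_Q^-$ be the maximal anticyclotomic quotient of $\cG_Q$ in which $\Sigma\setminus S$ splits completely. At each prime of $F$ below $Q$, diagonalize the torus, apply to $\Phi$ the integral operator that produces the vector \eqref{test}, and normalize the Haar measure as we did there. Call the result $\Phi_Q$. The construction of \cite[\S7.2]{HM} gives
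\[
\Theta^Q\in\I[[\cG_Q^-]],\qquad\Theta^Q(\chi)=(\xi\chi\cap\eta)\cap\delta_p^*\Phi_Q .
\]
We view induced representations as spaces of functions on $F_\q^2\setminus0$, homogeneous of degree $\hat\chi_\q^{-2}$. By \cite[\S5.2]{HM}, the vector on which $\Phi_Q$ is evaluated at $\p\in S$ is
\begin{equation}\label{mu}
\delta_\p(\chi_\p)(c,d)=\mu_\p(c\tau_\p+d),\qquad\mu_\p:=(\hat\chi_\p^{-1}\circ\mathrm N_{K_\p/F_\p})\cdot\chi_\p .
\end{equation}
Observe that $\mu_\p$ is the character of $G_{K_\p}$ on $T^-\otimes\xi\chi$. Define $\tilde\Theta^Q$ in the same way, translating the vectors \eqref{test} by the Weyl element, and put $\cL^Q=\Theta^Q\tilde\Theta^Q$.

\begin{lemma}\label{wald}
For each classical point $x$ there are a constant $c_x$ and a compatible system of elements $b_Q\in\cG_Q^-$ such that $\cL^Q(x)=c_x\,b_Q\,\theta_x^Q$ on $\cG_Q^-$, for every $Q$.
\end{lemma}

\begin{proof}
We compare values at finite order characters $\chi$. By Waldspurger's formula (see \cite[\S5.3]{HM}), $\cL^Q(x,\chi)$ is the product of a constant, the value of $\chi$ on a fixed idele, the central value $L^Q$, and local factors at $\Sigma\cup Q$.

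At $\Sigma\setminus S$ the local factors do not depend on $\chi$. Below $Q$ the torus is split, and the local factor is a product of two Hecke zeta integrals of \eqref{test}. Together these give $g_Q(\chi)$.

Let $\p\in S$ have norm $q$, and let $\alpha$ be the ordinary Satake parameter, normalized as for $T^-$. By loc.\ cit., the local factor is a constant times $(1-\alpha^{-2})/(1-\alpha^2q^{-2})$ if $\chi_\p$ is trivial. It is the same constant times $q^n\alpha^{-2n}$ if $\chi_\p$ has conductor $\p^n$ with $n\geq1$. This agrees with the factor of $e_p(\xi\chi,0)$ at $\p$. Indeed $\chi_\p$ has odd order and is trivial on $F_\p^\times$, so its Gauss sum is $q^n$ by \cite{FQ}.
\end{proof}

\subsection{A Gross--Zagier formula for the whole plectic point}

Identify the pro-$p$ part of $\prod_{\p\in S}K_\p^\times/F_\p^\times$ with $\Z_p^e$, compatibly with the factors.

\begin{lemma}
There are conjugation-stable sets $Q_m$ of neutral primes split over $F$, of bounded cardinality, and characters $\kappa_m:\cG_{Q_m}^-\to(\Z/p^m)^e$ that restrict at $S$ to the projection $\Z_p^e\to(\Z/p^m)^e$.
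\end{lemma}

\begin{proof}
By Kummer theory, \eqref{big} and Chebotarev, there are degree one neutral primes $v$, with $q_v\equiv1\pmod{p^m}$, such that the $\Sigma$-units modulo $p^m$-th powers map isomorphically to $\prod_v(\mathfrak o_K/v)^\times/p^m$. Since $\Sigma$ generates the class group, any family of local characters at $\Sigma$ with values in $(\Z/p^m)^e$ then extends to a global character ramified only at $\Sigma$ and these primes. Prescribe the given characters at $S$ and the trivial ones at $\Sigma\setminus S$, and take the anti-invariant part of an extension.
\end{proof}

Taking limits along the $\kappa_m$, we obtain elements $\Theta$, $\tilde\Theta$, $\cL=\Theta\tilde\Theta$ and $D$ of $\I[[s_1,\dots,s_e]]$. We also obtain a complex $C$ with determinant $D$, and characters $\mu_\p$ as in \eqref{mu}.

Put $R=\kk[[x,s]]$, with maximal ideal $\m$. For $\p\in S$ let $J_\p$ be the ideal generated by the variables $x_\sigma$ and $s_i$ that belong to $\p$, and put $J=\prod J_\p=\bigcap J_\p$. By \eqref{GS}, the map $z\mapsto\mu_\p(z)-1$ induces an isomorphism $\hat E_\p\simeq J_\p/\m J_\p$. The weight variables account for the plus part and the variables $s_i$ for the minus part. Thus
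\begin{equation}\label{ident}
\hat E_S=J/\m J\subseteq\m^r/\m^{r+1}.
\end{equation}
The next result contains the formulas of \cite{FG1} and \cite{HM} as its two extreme eigencomponents. The link between principal series in families and the spaces $\mathfrak E_\p$ comes from \cite{GR,HM}.

\begin{proposition}\label{GZ}
Modulo $\m^{r+1}$, each of $\Theta$ and $\tilde\Theta$ equals $P_\xi$ times a non-zero scalar.
\end{proposition}

\begin{proof}
Let $A$ be the quotient of $R$ by the $(r+1)$-th powers of all the variables. Let $\mathcal I_\q$ be the continuous induction of $\hat\chi_\q$ over $A$. For $I\subseteq S$, let $N_I$ be the space of continuous $A$-multilinear forms on $\prod_{\q\notin I}\mathcal I_\q$ with values in $A/\sum_{\p\in I}J_\p$. Modulo $J_\p$, the constant function $1$ spans a subrepresentation of $\mathcal I_\p$. Evaluating on it gives a complex
\[
0\to N'\to N_\emptyset\to\bigoplus_{\#I=1}N_I\to\dots\to N_S\to0,
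\]
where $N'$ is defined as the kernel. This complex is exact: on the underlying vector spaces, the part to the right of $N'$ is a completed tensor product of split surjections, one for each $\p\in S$.

For $I\neq\emptyset$, the module $N_I$ is a successive extension of modules $W_{I'}$ with $I'\supseteq I$. So $H^i(N_I)=0$ for $i\le d$, by \eqref{van}. Hence $\Phi$ comes from a class $\Phi'\in H^d(N')$. After multiplying by a fixed power of $p$, we may assume that this holds with integral coefficients.

Let $\mathcal I'_\p\subseteq\mathcal I_\p$ consist of the functions $y+\varphi$, with $y\in\kk$ constant and $\varphi$ valued in $J_\p$. Sending such a function to $(\varphi\bmod\m J_\p,\ y)$ identifies $\mathcal I_\p'\otimes_A\kk$ with $\mathfrak E_\p$, equivariantly. If all its arguments at $S$ lie in the spaces $\mathcal I'_\p$, a form in $N'$ takes values in $\bigcap J_\p=J$. Reducing modulo $\m J$, we obtain an equivariant map from $N'$ to the $\hat E_S$-valued functionals on $\bigotimes\mathfrak E_\p$ and the principal series outside $S$. On the tensor product of the Steinberg subspaces, this map is specialization at the origin. By uniqueness, it sends $\Phi'$ to a non-zero multiple of $\tilde\phi$.

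The vectors \eqref{mu} lie in $\mathcal I'_\p$ and reduce to \eqref{vec}. So, up to an error that tends to zero with $m$, the element $\Theta^{Q_m}(\kappa_m)$ lies in $J$. Its class modulo $\m J$ is computed by replacing $\kappa_m$ with the trivial character outside $S$. That class is the plectic point formed with different test vectors at $Q_m$ and at the primes $\q\mid p$ outside $S$.

By uniqueness of local toric functionals, this changes $P_\xi$ only by a scalar. At $\q$ the scalar is independent of $m$ and non-zero, because $E$ has good reduction there \cite[\S7.3]{HM}. At a prime below $Q_m$ it is an Euler factor $P_v$, which is a unit because $v$ is neutral. So the limit of these scalars is non-zero. The proof for $\tilde\Theta$ is the same.
\end{proof}

\subsection{The divisibility}

\begin{theorem}\label{mc}
Suppose that $\cL\ne0$. Then $D$ divides $\cL$ in $R$, and $H^1(C\otimes R/\m)$ has even dimension.
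\end{theorem}

\begin{proof}
Work on a small closed polydisc around the origin, and let $M_z$ be the representation at a point $z$. At the origin, the local cohomology vanishes at the primes of $\Sigma\cup Q_m$ not above $p$. The local conditions for regularity also hold at the primes above $p$ outside $S$. By shrinking, we may assume both facts on the whole polydisc. Then $M_z$ is regular outside $Z=\bigcup_\p V(J_\p)$, a set of codimension at least two.

Let $x$ be classical and let $z=(x,s)\notin Z$. Choose $Q(m)$ by Lemma \ref{koly}(i) at $z$, and pass to the limit in Theorem \ref{prop}. With Lemma \ref{wald} we obtain:
\begin{equation}\label{fibre}
D(x,\cdot)\text{ divides }\cL(x,\cdot)\text{ near }z .
\end{equation}
Since $\cL(x,\cdot)\neq0$ for some classical $x$, it follows that $D\ne0$.

The representation induced from $K$ to $F$ is symplectic, and the local conditions at $p$ are Lagrangian. So $C$ is skew self-dual on our polydisc \cite[Chapters 6 and 10]{Ne}. Through any point $z$ there is a line on which $D\neq0$. Over the local ring of this line at $z$, the module $H^2(C)$ is torsion and carries a non-degenerate alternating Cassels--Tate pairing. It therefore has an even number of generators. Hence $\dim H^1(C_z)=\dim H^2(C_z)$ is even for every $z$, including the origin.

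Now let $z=(x,s)\notin Z$ be any point with $s\ne0$. Comparing determinants shows that $M_z\not\simeq M_z^*$. So Lemma \ref{koly}(ii) gives conjugation-stable sets $Q(m)$ such that
\[
\partial:=\lim_m\partial_{Q(m)}D^{Q_m}\in\I[[s]]
\]
does not vanish at $z$.

For each pair $\{v,\bar v\}\subseteq Q(m)$, the character $\kappa_v-\kappa_{\bar v}$ is anticyclotomic and provides one variable $t$. Let $\delta_m$ be the coefficient, in $\cL^{Q_m\cup Q(m)}$, of the product of the squares of these variables. By Lemma \ref{wald} and the congruence in Theorem \ref{prop}, $\delta_m$ specializes at each classical point $x'$ to $\pm c_{x'}b_{Q_m}\partial_{Q(m)}\theta_{x'}^{Q_m}$. The sign depends only on $\#Q(m)$. Theorem \ref{prop} then gives
\[
\cL^{Q_m}\cdot\partial_{Q(m)}D^{Q_m}=\pm D^{Q_m}\delta_m
\]
at all classical points, hence identically. In the limit, $D$ divides $\cL\,\partial$. So $\cL/D$ is holomorphic at $z$.

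The poles of $\cL/D$ are thus contained in $Z\cup\{s=0\}$. This set has codimension at least two unless $e=1$. If $e=1$, we apply \eqref{fibre} at a general classical point $(x,0)$ and see that $\{s=0\}$ is not a pole. Hence $\cL/D$ is holomorphic.
\end{proof}

\subsection{Proof of the main theorem}\label{final}

Let $h=\dim\Sel_\xi$ and assume that $P_\xi\ne0$. By \eqref{ident}, we regard $P_\xi$ as a homogeneous polynomial of degree $r$. By Proposition \ref{GZ}, the initial form of $\cL$ is a non-zero multiple of $P_\xi^2$. Theorem \ref{mc} then shows that the initial form of $D$ divides $P_\xi^2$.

The fibre $C_0=C\otimes R/\m$ is Nekov\'a\v r's Selmer complex of $V\otimes\xi$. Let $C_0^*$ be that of $V\otimes\xi^{-1}$. By \cite[\S\S6.3 and 9.6]{Ne}, $H^2(C_0)$ is dual to $H^1(C_0^*)$, and there are exact sequences
\[
0\to\bigoplus_{\p\in S}\kk\,e_\p\to H^1(C_0)\to\Sel_{\xi^{-1}}\to0,\qquad
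0\to\bigoplus_{\p\in S}\kk\,e_\p^*\to H^1(C_0^*)\to\Sel_\xi\to0 .
\]
Here $e_\p$ and $e_\p^*$ come from $H^0(K_\p,V^-)=\kk$. Conjugation identifies $\Sel_{\xi^{-1}}$ with $\Sel_\xi$. So over $R$ the complex $C$ is given by a matrix of size $r+h$ with entries in $\m$. Hence $D\in\m^{r+h}$, and therefore $h\le r$. By Theorem \ref{mc}, $r+h$ is even.

Suppose that $h=r$. The linear part of the matrix is the Bockstein pairing
\[
\mathfrak B:H^1(C_0)\times H^1(C_0^*)\longrightarrow\m/\m^2,
\]
and $\det\mathfrak B$ must be a non-zero multiple of $P_\xi^2$. We compute the rows of the $e_\p$ from the map $R\Gamma(K_\p,\mu_\p)[-1]\to C$. The local Bockstein of $1\in H^0(K_\p,\kk)$ is the homomorphism $\mu_\p-1$, with values in $\m/\m^2$. An element $\tilde x\in H^1(C_0^*)$ above $x\in\Sel_\xi$ has a component in $H^1(K_\p,V^+)=K_\p^\times\hat\otimes\kk$ that lifts $\loc_\p x$. Local class field theory therefore gives
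\[
\mathfrak B(e_\p,\tilde x)=\pm\loc_\p x\in\hat E_\p=J_\p/\m J_\p ,
\]
with a sign independent of $\tilde x$. In particular $\mathfrak B(e_\p,e^*_{\p'})=0$.

Let $x_1,\dots,x_r$ be a basis of $\Sel_\xi$. By the block shape just found, $\det\mathfrak B$ is divisible by $\det(x_1\wedge\dots\wedge x_r)$. This polynomial is thus non-zero and divides $P_\xi^2$. It is multilinear, hence squarefree, so it divides $P_\xi$. Both have degree $r$, so they are proportional. This proves Theorem \ref{main}.

For Corollary \ref{cor}(i), the inequalities $r\le\operatorname{rank}E(H)_\xi\le h\le r$ show that $\Sel_\xi$ is spanned by global points. For (ii) there is nothing to prove if $P_\xi=0$. Otherwise $h\le1$ and $h$ is odd, so $h=1$. \qed

\end{document}
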